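\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\CS}{\operatorname{CS}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\e}{\varepsilon}

\begin{document}
\title{Unitarity and the parallelepiped of good roots}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A unitary Langlands quotient of a minimal principal series has its infinitesimal character in the fundamental parallelepiped (FPP). We show, for every split simple group not of type $G_2$, that it lies in a sharper region: the parallelepiped of the roots that are good for the inducing character. For the split classical groups we determine the unitary set exactly. It is the spherical unitary dual of the good root system. In particular this proves a conjecture of Pantano, Paul and Salamanca-Riba. The main tool is an irreducibility theorem for representations induced from unipotent ones, obtained from the theta correspondence.
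\end{abstract}

\section{Introduction}

The Langlands quotients of minimal principal series are among the simplest representations of a split real group to write down, but deciding which of them are unitary is difficult. Let $G$ be the group of real points of a split, simply connected, simple algebraic group. Such a quotient $J_{\nu,\delta}$ depends on a character $\delta$ of a finite group $M$ and on an infinitesimal character $\nu$. We take $\nu$ real and dominant, since the unitarity problem reduces to that case. The FPP inequality says that if $J_{\nu,\delta}$ is unitary, then
\begin{equation}\label{fpp}
0\le\la\nu,\alpha^\vee\ra\le1\qquad\text{for all simple roots }\alpha .
\end{equation}
It is due to Barbasch for trivial $\delta$ and to Miller \cite{Mi} for exceptional groups. Davis and Mason-Brown \cite{DM} proved it in general, as part of Vogan's FPP conjecture.

The bound (\ref{fpp}) does not see $\delta$. Call a root $\alpha$ \emph{good} if $\delta(\alpha^\vee(-1))=1$, and \emph{bad} otherwise. The good roots form a root system $\Delta_\delta$. Let $\Sigma_\delta$ be the simple system of its positive roots.

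\begin{thm}[Good-root FPP inequality]\label{thmA}
Suppose that $G$ is not of type $G_2$. If $J_{\nu,\delta}$ is unitary, then $\nu$ lies in the span of $\Delta_\delta$ and
\begin{equation}\label{good}
0\le\la\nu,\gamma^\vee\ra\le1\qquad\text{for all }\gamma\in\Sigma_\delta .
\end{equation}
\end{thm}

This implies (\ref{fpp}). Indeed, a simple coroot $\alpha^\vee$ that occurs in some $\gamma^\vee$, $\gamma\in\Sigma_\delta$, is bounded by (\ref{good}). If $\alpha^\vee$ occurs in none, then the dominant weight $\nu$ lies in the span of the other simple roots, and so is zero.

The gain is considerable. In $E_8$ the nontrivial $\delta$ give subsystems $E_7A_1$ and $D_8$, both of index two, and the regions (\ref{good}) for a Weyl orbit of characters reassemble into one parallelepiped for the subsystem. So the $255$ regions together have the volume of a single FPP. The non-unitarity part of Miller's theorem on the fundamental alcove \cite{Mi} is the instance of (\ref{good}) in which $\gamma$ is the highest root. We show in Section~\ref{sec:rem} that all the bounds (\ref{good}) are attained, and that $G_2$ has to be excluded.

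For classical groups we can replace the bound by an exact answer. For a root system $\Delta'$, let $\CS(\Delta')$ be the set of real $\nu$ in its span for which the spherical representation of a split $p$-adic group with root system $\Delta'$ is unitary. This set is explicitly known (see Section~\ref{sec:CS}).

\begin{thm}[The unitary set]\label{thmB}
Suppose that $G$ is of type $A$, $B$, $C$ or $D$. Then $J_{\nu,\delta}$ is unitary if and only if $\nu\in\CS(\Delta_\delta)$.
\end{thm}

Type $A$ is contained in Vogan's work \cite{V86}, and the case of trivial $\delta$ is Barbasch's theorem \cite{Ba10}. The comparison with $\CS(\Delta_\delta)$ by means of petite $K$-types \cite{Ba04} is a program of Barbasch and Pantano, described in \cite{BCP}. Where their case-by-case matching has been carried out, it gives Theorem~\ref{thmA} and the ``only if'' part of Theorem~\ref{thmB}; we give a short direct proof of both. For $SO(n+1,n)$, Pantano, Paul and Salamanca-Riba \cite{PPS14} proved ``only if'', conjectured ``if'', and verified it in small rank and for unipotent parameters. The principal new assertion here is the ``if'' part, for all $\delta$ and in all ranks.

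We do not prove the analogue of Theorem~\ref{thmB} in types $E$ and $F$. A classification for the exceptional groups, by Adams, van Leeuwen, Miller and Vogan, is announced in \cite{Mi}, and generic spherical parameters are treated uniformly in \cite{Ci}. We use neither, and our proofs involve no machine computation.

To prove unitarity one must exclude reducibility along complementary series. In the notation of Section~\ref{sec:setup}, where $J(\psi)$ is a unipotent Langlands quotient and $\chi[a,t]$ is the character $\chi(\det)|\det|^t$ of $GL(a,\R)$, the result is as follows.

\begin{thm}[Irreducibility Theorem]\label{thmC}
Let $\psi$ be a unipotent parameter, $\chi\in\{1,\sgn\}$, $a\ge1$ and $t\in\R$. Then $\chi[a,t]\rtimes J(\psi)$ is irreducible in each of the following cases:
\begin{enumerate}
\item[(i)] $2t+a$ is not an integer of good parity;
\item[(ii)] $t=0$ and $(\chi,a)$ is a block of $\psi$.
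\end{enumerate}
\end{thm}

For spherical representations, an irreducibility statement like (ii) was proved by other means in \cite[\S10]{Ba10}.

Sections~\ref{sec:back} and \ref{sec:int} set up notation and compare real and $p$-adic intertwining operators. Section~\ref{sec:non} proves Theorem~\ref{thmA} and the necessity in Theorem~\ref{thmB}. Theorem~\ref{thmC} is proved in Section~\ref{sec:irr}, and Theorem~\ref{thmB} is completed in Section~\ref{sec:unit}.

\section{Lie-theoretic background and notation}\label{sec:back}

Let $G=NAK$ be an Iwasawa decomposition, $M$ the centralizer of $A$ in $K$, and $\mathfrak a$ the complexified Lie algebra of $A$. Write $\Delta\supset\Delta_+$ for the roots and positive roots, and $W$ for the Weyl group. From a Chevalley basis form $Z_\alpha=X_\alpha-X_{-\alpha}$ and $w_\alpha=\exp(\pi Z_\alpha/2)\in K$, so that $w_\alpha^2=\alpha^\vee(-1)\in M$. Characters of $M$ are identified with weights modulo twice the weight lattice. Let $W(\Delta_\delta)$ be the Weyl group of $\Delta_\delta$, and $w_\delta$ its longest element.

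Let $I_{\nu,\delta}$ be the normalized principal series and $J_{\nu,\delta}$ its largest semisimple quotient. A $K$-type is \emph{fine} if every $iZ_\alpha$ has its eigenvalues in $[-1,1]$. We use the following facts from \cite[Ch.~4]{V81}. Each $\delta$ occurs in a fine $K$-type, whose restriction to $M$ is the multiplicity-free sum of the orbit $W\delta$. These fine $K$-types are the lowest $K$-types of $I_{\nu,\delta}$, and there is only one if $W(\Delta_\delta)$ is the whole stabilizer of $\delta$. The module $J_{\nu,\delta}$ is the sum of the composition factors containing them, and it is also the socle of $I_{-\nu,\delta}$.

\begin{lem}\label{herm}
If one summand of $J_{\nu,\delta}$ is unitary, then all are, and $w_\delta\nu=-\nu$. In particular $\nu$ lies in the span of $\Delta_\delta$.
\end{lem}

\begin{proof}
Embed $G$ in a split group $G'$ with connected algebraic center and the same derived group. Extend $\delta$ to $\delta'$, and extend $\nu$ by zero on the center. The dual group of $G'$ has simply connected derived group, so by Steinberg's theorem the stabilizer of $\delta'$ is $W(\Delta_\delta)$. Hence $J'=J_{\nu,\delta'}$ is irreducible. It restricts to $J_{\nu,\delta}$, and $G$ has finite index in $G'$ modulo the center. So $J'$ is unitary as soon as one summand is. It is then Hermitian, which by the Langlands classification means that some element of $W$ fixes $\delta'$ and sends $\nu$ to $-\nu$. That element lies in $W(\Delta_\delta)$. As $\nu$ is dominant, $w_\delta\nu=-\nu$.
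\end{proof}

Now suppose $w_\delta\nu=-\nu$. List the positive good roots $\gamma_1,\dots,\gamma_N$ in the order in which a minimal gallery from the dominant chamber to its negative crosses them. For a unitary representation $\sigma$ of $W(\Delta_\delta)$ put
\begin{equation}\label{hecke}
A_\sigma(\nu)=\sigma(w_\delta)\,
\frac{\la\nu,\gamma_N^\vee\ra+\sigma(s_{\gamma_N})}{\la\nu,\gamma_N^\vee\ra+1}\cdots
\frac{\la\nu,\gamma_1^\vee\ra+\sigma(s_{\gamma_1})}{\la\nu,\gamma_1^\vee\ra+1}.
\end{equation}
This operator is Hermitian and independent of the gallery. By Barbasch and Moy \cite{BM89}, $\nu\in\CS(\Delta_\delta)$ if and only if $A_\sigma(\nu)\ge0$ for all $\sigma$ (see \cite{BCP}). The condition can be tested on one component of $\Delta_\delta$ at a time. For a component of type $A$ it is enough to test the partitions with at most two rows \cite{Ba10}.

\section{Petite subspaces and intertwining operators}\label{sec:int}

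\subsection{Comparison of operators}

Let $E$ be a finite-dimensional unitary representation of $K$, and $E^\delta$ its $\delta$-eigenspace for $M$. Only even eigenvalues of $iZ_\alpha$ contribute to a vector of $E^\delta$ when $\alpha$ is good, and only odd ones when $\alpha$ is bad. Call a subspace $U\subset E^\delta$ \emph{petite} if
\begin{itemize}
\item it is stable under $w_\alpha$ for every good $\alpha$, and
\item for every root $\alpha$, only eigenvalues of $iZ_\alpha$ in $[-2,2]$ contribute to its vectors.
\end{itemize}
The spectral condition is imposed on $U$, not on all of $E$. For good $\alpha,\beta$ we have $w_\alpha^2=1$ and $w_\alpha w_\beta w_\alpha^{-1}=w_{s_\alpha\beta}$ on $U$. So $s_\alpha\mapsto w_\alpha$ makes $U$ a representation of $W(\Delta_\delta)$.

\begin{prop}\label{compare}
If $J_{\nu,\delta}$ is unitary and $U$ is petite, then $A_U(\nu)\ge0$.
\end{prop}

\begin{proof}
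By Frobenius reciprocity, intertwining operators act on the spaces $E^\delta$. The $SL(2,\R)$ calculation (see \cite[\S3]{Mi}) shows that the normalized operator for a simple root $\beta$ acts as a nonzero constant, independent of $E$, times $w_\beta\,c(\la\nu,\beta^\vee\ra,iZ_\beta)$. Here
\[
c(s,n)=\prod_{\substack{0<j<|n|\\ j\not\equiv n\ (2)}}\frac{s-j}{s+j}.
\]
Factor $w_\delta$ into simple reflections of $W$ and move the $w_\beta$ to the left. The operator $R:I_{\nu,\delta}\to I_{-\nu,\delta}$ for $w_\delta$ then acts as a constant times
\[
\dot w_\delta\prod_\alpha c(\la\nu,\alpha^\vee\ra,iZ_\alpha).
\]
Here $\dot w_\delta\in K$ represents $w_\delta$, and $\alpha$ runs over the positive roots made negative by $w_\delta$, in gallery order.

On $U$, the factor of a bad root is $c(s,\pm1)=1$. The factor of a good root is $(s+w_\alpha)/(s+1)$, because $w_\alpha$ acts by $1$ and $-1$ where $iZ_\alpha$ acts by $0$ and $\pm2$ respectively. The good roots occur in the order of a minimal gallery for $\Delta_\delta$. Finally, $\dot w_\delta$ differs from a product of good $w_\alpha$ by an element of $M$, which acts on every $U$ by the same sign. After rescaling $R$ once, we therefore have $R|_U=A_U(\nu)$ for every petite $U$.

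In particular $R=1$ on each fine $K$-type. The invariant form defined by $R$ factors through $J_{\nu,\delta}$, and on each summand it is a multiple of the unitary inner product. Each multiple is positive, as one sees on the fine $K$-types.
\end{proof}

\subsection{The large-$s$ limit}

The next lemma is the argument of \cite[\S\S5--6]{Mi}, applied to $\Delta_\delta$ in place of $\Delta$.

\begin{lem}\label{limit}
Suppose $w_\delta\nu=-\nu$. Let $\beta\in\Sigma_\delta$, and let $\sigma$ be the reflection representation of the component of $\Delta_\delta$ containing $\beta$. If $A_\sigma(\nu)\ge0$, then $\la\nu,\beta^\vee\ra\le1$.
\end{lem}

\begin{proof}
Suppose $\la\nu,\beta^\vee\ra>1$. The same then holds for $\beta'=-w_\delta\beta$. Let $\varpi$ be the sum of the fundamental weights of $\Delta_\delta$ for $\beta$ and $\beta'$, so that $w_\delta\varpi=-\varpi$. Choose a gallery that first crosses the roots orthogonal to $\varpi$. For $s\ge0$,
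\[
A_\sigma(\nu+s\varpi)=\sigma(w_\delta)B(s)A',
\]
where $A'$ is independent of $s$ and fixes $\varpi$. The operator $B(s)$ is a product of factors with $\la\nu+s\varpi,\gamma^\vee\ra>1$, so it is invertible, and it tends to $1$ as $s\to\infty$. The Hermitian operators $A_\sigma(\nu+s\varpi)$ thus have constant rank, and hence constant signature. But $\la A_\sigma(\nu+s\varpi)\varpi,\varpi\ra\to-|\varpi|^2$.
\end{proof}

\section{Proving non-unitarity}\label{sec:non}

By Lemma~\ref{herm}, Proposition~\ref{compare} and Lemma~\ref{limit}, Theorem~\ref{thmA} will follow once the reflection representation of each component of $\Delta_\delta$ is found in a petite subspace. For the necessity in Theorem~\ref{thmB} we need all the test representations of Section~\ref{sec:back}.

\subsection{The case in which all bad roots are long}\label{sec:long}

Assume that $G$ is not of type $G_2$ and that every bad root is long. This covers all $\delta$ in the simply laced types. Let $\mu$ be a fine $K$-type and $0\ne v\in\mu^\delta$. For $H\in\mathfrak a$ put
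\begin{equation}\label{Phi}
\Phi(H)=v\otimes H+\tfrac12\sum_{\gamma\in\Delta_+}Z_\gamma v\otimes[Z_\gamma,H]\ \in\ (\mu\otimes\mathfrak g)^\delta .
\end{equation}
The map $\Phi$ is injective, since $[Z_\gamma,H]\in\mathfrak g_\gamma+\mathfrak g_{-\gamma}$. For good $\alpha$ we have $Z_\alpha v=0$, and $w_\alpha$ permutes the $Z_\gamma$ up to sign. Hence $w_\alpha\Phi(H)=\Phi(s_\alpha H)$.

The eigenvalues of $iZ_\alpha$ on $\mu\otimes\mathfrak g$ lie in $[-3,3]$. So we need only show that $\pm3$ does not contribute to $\Phi(H)$ when $\alpha$ is bad. Since $\alpha$ is long, $iZ_\alpha$ has eigenvalues in $[-1,1]$ on $\bigoplus_{\gamma\ne\pm\alpha}\mathfrak g_\gamma$, which disposes of the terms with $\gamma\ne\alpha$. Let $v_\pm$ and $H_\pm$ be the components of $v$ and $H$ on which $Z_\alpha$ acts by $\pm i$ and $\pm2i$. In the two remaining terms, $v_\pm\otimes H_\pm$ has coefficient $1+\frac12(\pm i)(\pm2i)=0$. Thus $\Phi(\mathfrak a)$ is petite and isomorphic to $\mathfrak a$.

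\subsection{Particular details for $F_4$}

Take the short roots to be $\pm\e_i$ and $\frac12(\pm\e_1\pm\e_2\pm\e_3\pm\e_4)$. The nontrivial characters of $M$ form two orbits. One consists of the three characters $\e_i+\e_4$, $i\le3$. For these every short root is good, so Section~\ref{sec:long} applies. The other is the orbit of $\delta=\e_4$, for which $\Delta_\delta=B_3\times\{\pm\e_4\}$.

Let $E$ be the $26$-dimensional representation of $G$, whose nonzero weights are the short roots. On $E$ the eigenvalues of $iZ_\alpha$ lie in $[-2,2]$ for short $\alpha$, and in $[-1,1]$ for long $\alpha$. Let $y_i$ span the $(-1)$-eigenspace of $w_{\e_i}$ in the sum of the weight spaces for $\pm\e_i$. If $\alpha$ is a root not involving $\e_i$, then $\e_i\pm\alpha$ is not a weight, so $Z_\alpha y_i=0$. Therefore $\C y_4$ is petite and affords the reflection representation of the component $\{\pm\e_4\}$.

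Next let $\mu$ be a fine $K$-type for the first orbit, with basis $v_i$ of $M$-character $\e_i+\e_4$. Every short $Z_\alpha$ kills $\mu$, so all eigenvalues on $\mu\otimes E$ lie in $[-2,2]$. The vectors $u_i=v_i\otimes y_i$, $i\le3$, have character $\delta$. The element $w_{\e_j}$ negates $u_j$ if $j\le3$ and fixes the other $u_i$. For $\{i,j,k\}=\{1,2,3\}$, the elements $w_{\e_i\pm\e_j}$ exchange the lines $\C u_i$ and $\C u_j$ and fix $u_k$. So the $u_i$ span a petite copy of the reflection representation of $B_3$.

\subsection{Particular details for the classical groups}\label{sec:cl}

Up to conjugacy and diagram automorphisms, either $\delta=\sum_{i\in S}\e_i$ for a set $S$ of indices, or $G$ is a spin group and $\delta=\frac12\sum_1^n\e_i$.

In the first case let $p=|S|$ and $q=n-p$. Then $\Delta_\delta$ is $A_{p-1}A_{q-1}$, $B_pB_q$, $D_pC_q$ or $D_pD_q$, according to the type of $G$. We use tensor spaces, in the spirit of \cite{CT}. Let $E$ be the standard representation. Let $U_S\subset E^{\otimes p}$ be spanned by the tensors of weight vectors that have, for each $i\in S$, exactly one factor of weight $\pm\e_i$.

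A root involving two indices acts on at most two factors, with eigenvalues in $[-1,1]$ on each. A root involving one index acts on at most one factor, with eigenvalues in $[-2,2]$. So $U_S$ is petite. The Weyl group of the roots supported in $S$ permutes the basis lines freely, so $U_S$ is a multiple of its regular representation. The other factor of $W(\Delta_\delta)$ acts trivially.

For that other factor use $U_{S^c}$, which has the same $M$-character in types $A$, $B$, $D$. In type $C$ use $\det\otimes U_{S^c}$, where $K=U(n)$. This is still petite, because $iZ_\alpha$ acts on $\det$ by $0$ for short $\alpha$ and by $\pm1$ for long $\alpha$, and in the latter case its eigenvalues on $E$ lie in $[-1,1]$.

In the second case $\Delta_\delta=A_{n-1}$. Write the standard representation as $\C^{n+1}\oplus\C^n$ or $\C^n\oplus\C^n$ under $K$, and let $f_i$ be a basis of the second summand with $M$-characters $\e_i$. For a set $T$ of $k$ indices put $f_T=\bigwedge_{i\in T}f_i$. Let $v_T$ be a vector of weight $\delta-\sum_{i\in T}\e_i$ in the full spin representation. All eigenvalues on $\Lambda^k\C^n$ and on the spin representation lie in $[-1,1]$. So the vectors $f_T\otimes v_T$ span a petite subspace. The group $S_n$ permutes their lines, and the stabilizer of $T$ fixes $f_T\otimes v_T$. We obtain the permutation representation on $k$-element sets, and these contain all partitions with at most two rows.

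This proves Theorem~\ref{thmA} and the ``only if'' part of Theorem~\ref{thmB}.\hfill$\square$

\section{Proof of the Irreducibility Theorem}\label{sec:irr}

\subsection{Parameters}\label{sec:setup}

A \emph{space} $V$ is either symplectic of dimension $2r$, or quadratic of signature $(r+d,r)$ with $d\in\{0,1,2\}$. Put $\epsilon=1$ or $-1$ respectively. A \emph{dual pair} $(V,V')$ has one member of each kind, and we fix the value of $d$ for the pair. The group $G(V)$ is $O(V)$ or $Sp(V)$, except that $Sp(V)$ is replaced by $Mp(V)$ when $d=1$. An integer has \emph{good parity} if it is congruent to $d+1$ modulo $2$. Let $\omega=\omega_{V,V'}$ be the smooth Weil representation.

If $V=X\oplus V_0\oplus X^*$ with $X$ isotropic of dimension $a$, write $\tau\rtimes\sigma$ for normalized induction from the stabilizer of $X$. Its Levi factor is $GL(a)\times G(V_0)$, and the square root of its modulus is $|\det|^{(\dim V_0+a+\epsilon)/2}$. In the mixed model of $\omega$, evaluation at $0$ is a surjection $\omega_{V,V'}\to\omega_{V_0,V'}$ which is equivariant for this parabolic. The unipotent radical acts trivially on the target, and $GL(a)$ acts by $\xi_V(\det)|\det|^{\dim V'/2}$. Here $\xi_V=1$ for $O(V)$ and $\xi_V=\sgn^{d/2}$ for $Sp(V)$. For $Mp(V)$ it is a genuine character, which we absorb into the symbol $\rtimes$, and we then write $\xi_V=1$.

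Let $\eta_i=\chi_i|\cdot|^{t_i}$, with $\chi_i\in\{1,\sgn\}$ and $t_i$ real. The composition factors of $I=\eta_1\times\dots\times\eta_r\rtimes1$ depend only on its \emph{parameter}, the multiset
\[
\varphi=\{\eta_1^{\pm1},\dots,\eta_r^{\pm1}\}\cup\varphi_0 .
\]
Here $\varphi_0=\{1\}$ for $Sp(V)$, $\varphi_0=\{1,\sgn\}$ for $O(r+2,r)$, and $\varphi_0$ is empty otherwise. Let $k$ be the number of $i$ with $\chi_i\ne\xi_V$. Define the $K$-type $\mu_k$ to be $1\boxtimes\Lambda^k\C^r$ for $O(r+d,r)$, and to have highest weight $(\frac d2,\dots,\frac d2)-(0^{r-k},1^k)$ in the symplectic case. It is fine, and occurs once in $I$. Let $J(\varphi)$ be the composition factor containing it. This is a Hermitian representation, and it is a quotient of $I$ when $t_1\ge\dots\ge t_r\ge0$.

A \emph{block} $(\chi,c)$ is the multiset of characters $\chi|\cdot|^x$ with $x$ in the string $[c]=\{\frac{c-1}2,\frac{c-3}2,\dots,\frac{1-c}2\}$. A \emph{unipotent parameter} is a parameter which is a union of blocks whose sizes $c$ have good parity.

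Conjugation by a similitude of multiplier $-1$ exchanges the two versions ($d=0,2$) of $J(\varphi)$ for $Sp(V)$. For $Mp(V)$ it exchanges $J(\varphi)$ and $J(\varphi\otimes\sgn)$. For $O(V)$ the latter exchange is effected by the character extending $1\boxtimes\det$. These operations do not affect irreducibility. So in proving Theorem~\ref{thmC} we may assume that any one chosen block has $\chi=\xi_V$.

\subsection{Review of the theta correspondence}

We use three known results. The smooth and Harish-Chandra module versions of the correspondence agree \cite{BS}.

\medskip\noindent{\bf (H)} (Howe \cite{Ho}.) For irreducible $\pi$, the largest $\pi$-isotypic quotient of $\omega$ is $\pi\otimes\Theta(\pi)$. If $\Theta(\pi)\ne0$, it has finite length and a unique irreducible quotient $\theta(\pi)$. The \emph{degree} of a $K$-type is the least degree in which it occurs in the Fock model. The least degrees in $\pi$, $\Theta(\pi)$ and $\theta(\pi)$ are equal, and the $K$-types of that degree match under the correspondence of joint harmonics.

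The degree is the total number of boxes in the orthogonal case, and $\sum|a_i|$ for the highest weight $(\frac d2+a_i)_i$ in the symplectic case. Restricting to $M$ shows that every $K$-type of $I$ has degree at least $k$. The types $\mu_k$ of the two members of a dual pair have degree $k$ and correspond to each other.

\medskip\noindent{\bf (S)} (Siegel principal series \cite{KR,LZ,Lo,Ya}.) Let $\mathbf V$ be split of dimension $2b$. If $\mathbf V$ is symplectic, then $\chi[b,t]\rtimes1$ is irreducible unless $2t+b$ is an integer of good parity.

Put $\mathbf I=\xi_{\mathbf V}[b,0]\rtimes1$. For suitable $V'$ of dimension $b+\epsilon$, evaluation at $0$ gives a $G(V')$-invariant map $\omega_{\mathbf V,V'}\to\mathbf I$, with image $R(V')$. If $\mathbf V$ is symplectic and $b$ has good parity, then $\mathbf I=\sum R(V')$, the sum being over all signatures $(p,q)$ with $p+q=b+1$ and $p-q\equiv d\pmod4$. If $\mathbf V$ is quadratic and $b$ is odd, then $\mathbf I=R(V')+R(V')\otimes\det$.

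\medskip\noindent{\bf (C)} (Conservation inequality \cite{SZ}.) Let $\sigma$ be an irreducible representation of $G(V_0)$. For quadratic $V_0$, suppose that $\sigma$ occurs in $\omega_{V_0,V_1'}$ and $\sigma\otimes\det$ in $\omega_{V_0,V_2'}$. For symplectic $V_0$, suppose that $\sigma$ occurs in both, and that the values of $p-q$ for $V_1'$ and $V_2'$ are distinct but congruent modulo $4$. Then
\[
\dim V_1'+\dim V_2'\ge2(\dim V_0+\epsilon)+2 .
\]

\subsection{An induction principle}

Call an intertwining map $\omega\to\sigma\otimes\sigma'$ \emph{full} if no nonzero $K$-finite functional on $\sigma$ annihilates its image. For irreducible $\sigma$, every nonzero map is full. The following is a form of the induction principle of Kudla and Adams--Barbasch \cite{AB}. The integral is the one used for $p$-adic groups in \cite{GI}.

\begin{lem}\label{ind}
Let $\ell:\omega_{V_0,V_0'}\to\sigma\otimes\sigma'$ be full, and put $c=\dim V_0+\epsilon-\dim V_0'$, where $\epsilon$ refers to $V_0$. Form $V$ and $V'$ by adding $a$ hyperbolic planes to each space. If $z=t+(a+c)/2$ is not an integer less than $a$, then there is a full map
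\[
\omega_{V,V'}\longrightarrow\bigl((\chi\xi_V)[a,t]\rtimes\sigma\bigr)\otimes\bigl((\chi\xi_{V'})[a,-t]\rtimes\sigma'\bigr).
\]
\end{lem}

\begin{proof}
Write $V=X\oplus V_0\oplus X^*$ and $V'=Y\oplus V_0'\oplus Y^*$. Realize $\omega_{V,V'}$ on Schwartz functions from $\Hom(Y,V)$ to $\omega_{V,V_0'}$. Let $e:\omega_{V,V_0'}\to\omega_{V_0,V_0'}$ be evaluation at $0$, and fix an isomorphism $x_0:Y\to X$. Put
\[
T\phi(g,g')=\int_{GL(Y)}\ell e\bigl((\omega(g,g')\phi)(x_0m)\bigr)\,\chi(\det m)|\det m|^z\,dm .
\]
This is a Godement--Jacquet integral of a Schwartz function on $a\times a$ matrices. It converges for $z>a-1$, and continues meromorphically with poles only at $z=a-1,a-2,\dots$.

Both unipotent radicals act trivially on the integrand, because $x_0m$ has image in the isotropic space $X$. The group $G(V_0)\times G(V_0')$ acts through $\sigma\otimes\sigma'$. A change of variables shows that $GL(X)$ and $GL(Y)$ act through $\chi\xi_V$ and $\chi\xi_{V'}$, with exponents
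\[
\tfrac12\dim V_0'+z=t+\tfrac12(\dim V_0+a+\epsilon),\qquad
\tfrac12\dim V-z=-t+\tfrac12(\dim V_0'+a-\epsilon).
\]
So $T$ has the stated target.

Let $f$ be a nonzero $K$-finite vector in the contragredient of the first factor. Translating, we may assume $f(1)\ne0$. As $\ell$ is full, there are a vector $\phi_0$ and a functional $v'$ on $\sigma'$ with $\la\ell e(\phi_0),f(1)\otimes v'\ra\ne0$. Take $\phi$ to be $\phi_0$ times a nonnegative bump function concentrated near $x_0$. The pairing of $T\phi(\cdot,1)$ with $f\otimes v'$ is then an integral over a small neighborhood of $x_0$ in the manifold of injective maps $Y\to V$ with isotropic image. It converges for every $z$, and is nonzero when the support is small enough.
\end{proof}

\begin{lem}\label{lift}
Let $(\xi_V,c)$ be a block of a unipotent parameter $\psi$ of $G(V)$, and let $V'$ be the partner of dimension $\dim V+\epsilon-c$. Then $\theta(J(\psi))=J(\psi')$, where $\psi'$ is obtained by deleting the block and multiplying by $\xi_V\xi_{V'}$.
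\end{lem}

\begin{proof}
First take a dual pair with equal Witt indices. The number $c_0=\dim V+\epsilon-\dim V'$ lies in $\{-1,0,1\}$, and changes sign when the members are exchanged. Label them for the moment so that $c_0\ge0$. Start from Witt index $0$, and apply Lemma~\ref{ind} repeatedly with $a=1$ and $t_i\ge0$. We obtain a full map $\omega\to I\otimes I'$, where $I$ is dominant and $I'$ is induced from the characters $\xi_V\xi_{V'}\eta_i^{-1}$. Since $J(\varphi)$ is a quotient of $I$, its lift is a subquotient of $I'$. By (H) the lift contains $\mu_k$, so it is $J(\varphi')$.

Now add a hyperbolic plane to either member, say $V$, raising $c_0$ by $2$. Evaluation at $0$ and Frobenius reciprocity give a nonzero map from the new Weil representation to
\[
\bigl(\xi_V|\cdot|^{-(c_0+1)/2}\rtimes J(\varphi)\bigr)\otimes J(\varphi').
\]
By (H), the new lift of $J(\varphi')$ is the factor containing $\mu_k$. Its parameter is $\varphi\cup\{\xi_V|\cdot|^{\pm(c_0+1)/2}\}$.

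Repeating this step, and taking account of $\varphi_0$ and $\varphi_0'$, builds up the block $(\xi_V,c)$. Every $\psi$ containing the block arises in this way. The only point to check is the exponent $0$, which is added when $c_0=-1$. In that case $\xi_V\notin\varphi_0$, so $\xi_V$ is indeed one of the $\eta_i$.
\end{proof}

\subsection{Proof of Theorem~\ref{thmC}}

Let $\sigma=J(\psi)$, a representation of $G(V_0)$, and let $\Pi=\chi[a,t]\rtimes\sigma$, a representation of $G(V)$. Then $\Pi$ is a subquotient of a principal series, and by Frobenius reciprocity it contains the corresponding $\mu_k$, exactly once. It suffices to show that \emph{every irreducible quotient $\pi$ of $\Pi$ contains $\mu_k$}. Indeed, the hypotheses are symmetric under $t\mapsto-t$, so by Hermitian duality every irreducible submodule then contains $\mu_k$ as well. Multiplicity one forces $\Pi$ to be irreducible.

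\medskip\noindent{\bf Removing a block.}
Suppose that $\sigma$ corresponds to $J(\psi')$ on $G(V_0')$, that $z=t+(a+c)/2$ is allowed in Lemma~\ref{ind}, and that
\[
\Pi'=(\chi\xi_V\xi_{V'})[a,-t]\rtimes J(\psi')
\]
is irreducible. The lemma gives a nonzero map $\omega\to\pi\otimes\Pi'$, so $\pi=\theta(\Pi')$. By (H), $\pi$ contains $\mu_k$. Thus $\Pi$ is irreducible.

In case (i), $z$ is never an integer, since $c$ has good parity. If $V_0=0$ is symplectic, the theorem is part of (S). If $V_0$ is quadratic of dimension at most $1$, take $V_0'=0$, so that $c\in\{-1,0\}$. In all other cases remove a block by Lemma~\ref{lift}, and use induction on the number of blocks.

In case (ii), a block of size $c>a$ can be removed in the same way, because then $z>a-1$, and $\Pi'$ again satisfies (ii). So we may assume that every block of $\psi$ has size at most $a$, and that $\chi=\xi_V$.

\medskip\noindent{\bf Doubling.}
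The link between induced representations and double theta lifts used here goes back to He \cite{He}, and is central to \cite{BMSZ}. Let $V_0^-$ be $V_0$ with its form negated, and put $\mathbf V=V\oplus V_0^-$. This space is split of dimension $2b$, where $b=\dim V_0+a$, and $b$ has the parity required in (S). Realize $\mathbf I$ using the stabilizer of the maximal isotropic subspace $L=X\oplus\{(v,v):v\in V_0\}$. For $F\in\mathbf I$, $f\in\Pi^\vee$ and $v\in\sigma$ put
\begin{equation}\label{double}
B(F,f,v)=\int_K\int_{G(V_0)}F(\kappa,h)\,\la\sigma(h)v,f(\kappa)\ra\,dh\,d\kappa ,
\end{equation}
where $K$ is the maximal compact subgroup of $G(V)$.

We check absolute convergence. Let $h$ have Cartan coordinates $u_1\ge u_2\ge\dots\ge0$. On $\Lambda^bL$, the element $(1,h)^{\pm1}$ multiplies lengths by $\prod\cosh u_i$. Hence $F(\kappa,h)=O\bigl(e^{-\frac12(b+\epsilon)\sum u_i}\bigr)$. The exponents of $\psi$ are at most $(a-1)/2$ in absolute value. By Harish-Chandra's estimate for spherical functions, the matrix coefficient is therefore at most a polynomial in $u$ times $e^{\frac12(a-1)\sum u_i-\rho(u)}$. The Haar density is $O(e^{2\rho(u)})$, and the coordinates of $\rho$ are at most $(\dim V_0+\epsilon-1)/2$. The product is at most a polynomial times $e^{-\sum u_i}$, as required.

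The stabilizer of $L$ in $G(V)\times G(V_0)$ consists of the pairs $(p,h)$ in which $p$ stabilizes $X$ and has $G(V_0)$-component $h$. Under it, $F$ transforms by $\xi_V|\det|^{(b+\epsilon)/2}$ on $X$, which is the normalized inducing character of $\Pi$. So $B$ is invariant under $G(V)\times G(V_0)$. The orbit of $L$ is open, since it consists of the maximal isotropic subspaces that meet $V_0^-$ trivially. Taking for $F$ a bump function in this orbit shows that $B(\cdot,f,\cdot)\ne0$ for every $f\ne0$.

Restrict $B$ to $f\in\pi^\vee$. It is nonzero on one of the summands in (S). We have
\[
\omega_{\mathbf V,V'}=\omega_{V,V'}\otimes\overline{\omega_{V_0,V'}},
\]
and $\sigma$ is Hermitian. So if $B$ is nonzero on $R(V')$, then $\sigma$ occurs in $\omega_{V_0,V'}$. If it is nonzero on $R(V')\otimes\det$, then $\sigma\otimes\det$ occurs. Here $\dim V'=\dim V_0+\epsilon+a$.

On the other hand, $(\xi_V,a)$ is a block of $\psi$. By Lemma~\ref{lift}, $\sigma$ already occurs with the partner of dimension $\dim V_0+\epsilon-a$. The two dimensions add up to $2(\dim V_0+\epsilon)$. So (C) excludes the twist by $\det$ and every signature except $p-q=d$.

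For the remaining $V'$, the form $B$ yields a nonzero $G(V')$-invariant sesquilinear pairing between $\Theta(\pi)$ and $\Theta(\sigma)$. Thus $\theta(\sigma)$ is a subquotient of the Hermitian dual of $\Theta(\pi)$. Since $\chi=\xi_V$, the integer $k$ is the same for $\sigma$ and $\Pi$. By (H), $\theta(\sigma)$ contains $\mu_k$, and therefore so does $\Theta(\pi)$. All $K$-types of $\pi$ have degree at least $k$. A last application of (H) shows that $\pi$ contains $\mu_k$.\hfill$\square$

\section{Proving unitarity}\label{sec:unit}

We now assume that $G$ is classical and $\nu\in\CS(\Delta_\delta)$.

Suppose first that $G$ is of type $A$, or that $\delta$ is the spin weight of Section~\ref{sec:cl}. Then $\Delta_\delta$ is the root system of a Levi subgroup with factors of type $A$, and $\delta$ extends to a character of it. In type $A$ the real and $p$-adic spherical unitary sets coincide \cite{V86,Ba10}. So a summand of $J_{\nu,\delta}$ occurs in a unitarily induced representation, and Lemma~\ref{herm} applies.

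In the other cases $\delta=\sum_{i\in S}\e_i$, and we may work with $O(n+1,n)$, $Sp(2n,\R)$ or $O(n,n)$. Let $\varphi$ be the parameter given by the characters $\sgn|\cdot|^{\nu_i}$ for $i\in S$ and $|\cdot|^{\nu_i}$ for $i\notin S$. The pullback of $J(\varphi)$ to $G$ contains a summand of $J_{\nu,\delta}$. By Lemma~\ref{herm} it suffices to show that $J(\varphi)$ is unitary.

\subsection{The $p$-adic classification}\label{sec:CS}

We recall the result of Barbasch--Moy and Barbasch (\cite{BM96}, \cite[\S3]{Ba10}; see also \cite{BCP}). It says that a unitary spherical parameter of a classical group is the sum of half the neutral element of a nilpotent orbit and a generic unitary parameter for the centralizer.

Explicitly, let $\Delta'$ be of type $B$, $C$ or $D$, and let $\lambda\in\CS(\Delta')$. Good parity means even in type $B$ and odd otherwise. Form the multiset $\{\pm\lambda_i\}$, with one extra $0$ in type $C$. It is a union of strings $[c]$, for distinct $c$ of good parity, and of pairs $([a]+t)\cup([a]-t)$. For each $a$, the numbers $t$ that occur satisfy the following conditions.
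\begin{itemize}
\item If $a$ does not have good parity, then $0\le t<\frac12$.
\item If $a$ has good parity, then $0\le t<1$, and no two entries have sum $1$. When the entries are listed by increasing distance from $\frac12$, those exceeding $\frac12$ occupy odd positions. If their number is odd and $a$ is not one of the $c$, then the last entry is $0$.
\end{itemize}

Apply this to both factors of $\Delta_\delta$. We obtain a unipotent parameter $\psi$ such that $J(\varphi)$ is the factor containing $\mu_k$ of
\begin{equation}\label{Pit}
\Pi(t)=\chi_1[a_1,t_1]\times\dots\times\chi_m[a_m,t_m]\rtimes J(\psi).
\end{equation}
The conditions above hold in each \emph{class}, that is, for the entries $t_i$ with a given value of $(\chi_i,a_i)$.

The representation $J(\psi)$ is unitary. Its constituents on the connected algebraic group lie in the $L$-packet, and hence in the Arthur packet, of a unipotent Arthur parameter \cite{ABV}. Such representations are unitary by \cite{BMSZ}, or by \cite{AIMV}.

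\subsection{Deformation}

An entry $t_i=0$ can be deleted, since restoring it amounts to unitary induction. So we may assume that each class of good parity has an even number of entries, unless $(\chi,a)$ is a block of $\psi$. Then $t$ lies in the closure of the open set $\Omega\subset(0,1)^m$ defined by these conditions:
\begin{itemize}
\item in each class, the distances from $\frac12$ are distinct;
\item in a class of good parity, the entries in even positions are less than $\frac12$;
\item in every other class, all entries are less than $\frac12$.
\end{itemize}
The matrix coefficients of $\mu_k$ depend continuously on $t$, and positive definiteness passes to limits. So the next proposition completes the proof of Theorem~\ref{thmB}. The deformation follows the pattern of \cite{Ba10}.

\begin{prop}
For almost all $t\in\Omega$, the representation $\Pi(t)$ is irreducible and unitary.
\end{prop}

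\begin{proof}
We use two facts. First, a representation induced from an irreducible one becomes irreducible after almost every twist by a positive character of the Levi subgroup \cite{SV}. Second, for real $s$ the representation $\chi[a,s]\times\chi'[a',0]$ of $GL(a+a',\R)$ is irreducible unless
\begin{equation}\label{GL}
|s|-\tfrac12|a-a'|\ \text{ is an integer which is }\ \begin{cases}\ge1,&\chi=\chi',\\ \ge2,&\chi\ne\chi'\end{cases}
\end{equation}
(see \cite{HL} and \cite[Theorem~1.1]{Go}).

Let $N(t):\Pi(t)\to\Pi(-t)$ be the long intertwining operator, normalized to be the identity on $\mu_k$. For real $t$ it defines an invariant Hermitian form wherever it is regular. Up to a scalar it is a product of operators of corank one, attached to the representations
\begin{equation}\label{pieces}
\chi_i[a_i,\pm t_i]\rtimes J(\psi)\qquad\text{and}\qquad\chi_i[a_i,\pm t_i]\times\chi_j[a_j,\pm t_j]
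\end{equation}
(the latter in either order). Each factor depends on a single linear function of $t$. When its source and target are irreducible, a scalar multiple of it is holomorphic and invertible. So the signature of $N(t)$ on each $K$-type is constant along any path on which all the representations (\ref{pieces}) are irreducible.

We argue by induction on $m$, the case $m=0$ being the unitarity of $J(\psi)$. Choose a class $(\chi,a)$. If it has at least two entries, let $t_1,t_2$ be the first two, and move $t_1$ along the segment to $t_2$. Note that $t_2<\frac12$. If it has a single entry $t_1$, move that entry to $0$.

We claim that the representations (\ref{pieces}) are irreducible along the whole path, including its end. For the first kind this is Theorem~\ref{thmC}(i), except when $a$ has good parity and $t_1=0$. In that case the class is a singleton, so $(\chi,a)$ is a block of $\psi$, and Theorem~\ref{thmC}(ii) applies.

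For the second kind, $s=\pm t_i\pm t_j$ satisfies $|s|<2$. So (\ref{GL}) requires $\chi_i=\chi_j$ and $|a_i-a_j|\le1$. If $|a_i-a_j|=1$, then one of the two entries is less than $\frac12$, so $|s|<\frac32$ and (\ref{GL}) fails. If $a_i=a_j$, then (\ref{GL}) means $t_i+t_j=1$, so the two entries are equidistant from $\frac12$. On our path this happens only at the end, where $t_1=t_2<\frac12$ and the sum is less than $1$. The claim follows.

For almost all $t$, the representation at the end of the path is irreducible. Indeed, it is induced from an irreducible representation of a Levi subgroup, twisted by a generic character. That representation involves $\chi[a,0]\times\chi[a,0]$ in the first case, and $\chi[a,0]\rtimes J(\psi)$ in the second. The representation at the end of the path also has the same composition factors as
\[
\bigl(\chi[a,t_2]\times\chi[a,-t_2]\bigr)\rtimes\Pi(t')\qquad\text{or}\qquad\chi[a,0]\rtimes\Pi(t')
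\]
respectively, where $t'$ consists of the remaining entries. These entries satisfy the conditions defining $\Omega$, so $\Pi(t')$ is unitary by induction. The representation in parentheses is a Stein complementary series, and is unitary because $t_2<\frac12$.

Thus the representation at the end of the path is irreducible and unitary. The form defined by $N$ is therefore positive definite there, and hence also at $t$.
\end{proof}

\subsection{Sharpness, and other groups}\label{sec:rem}

Let $\rho_\delta$ be half the sum of the positive good roots, and conjugate the pair $(\rho_\delta,\delta)$ so that $\rho_\delta$ is dominant. View $\delta$ as an element of the dual group. Together with a principal $SL(2)$ in its centralizer, it defines an Arthur parameter whose $L$-packet consists of the summands of $J_{\rho_\delta,\delta}$. These are unitary by \cite{AIMV}. So for every Weyl orbit of characters, all the upper bounds in (\ref{good}) are attained at once.

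Theorems~\ref{thmA} and \ref{thmB} are both false for $G_2$. The unitary ladder representation of split $G_2$ has the three-dimensional fine $K$-type as its lowest $K$-type \cite{V94}. It is therefore some $J_{\nu,\delta}$, with $\Delta_\delta$ a pair of orthogonal root lines. On the three orthogonal pairs of positive coroots, its infinitesimal character takes the values $(1,\frac53)$, $(2,\frac43)$ and $(3,\frac13)$. Each pair violates (\ref{good}).

Finally, Theorem~\ref{thmC} includes $Mp(2n,\R)$, and the deformation above applies to that group without change. Combined with the unipotent case in \cite{PPS14} and the necessary condition in \cite{PPS10}, it also gives the metaplectic form of the conjecture of Pantano, Paul and Salamanca-Riba.

\begin{thebibliography}{99}\small
\bibitem{AB} J.~Adams and D.~Barbasch, Genuine representations of the metaplectic group, Compositio Math. 113 (1998).
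\bibitem{ABV} J.~Adams, D.~Barbasch and D.~Vogan, \emph{The Langlands classification and irreducible characters for real reductive groups}, Birkh\"auser, 1992.
\bibitem{AIMV} J.~Adams, A.~Ionov, L.~Mason-Brown and D.~Vogan, The unitarity of Arthur packets for real reductive groups, arXiv:2606.01609.
\bibitem{BS} Y.~Bao and B.~Sun, Coincidence of algebraic and smooth theta correspondences, Represent. Theory 21 (2017).
\bibitem{Ba04} D.~Barbasch, Relevant and petite $K$-types for split groups, in \emph{Functional Analysis VIII}, Aarhus, 2004.
\bibitem{Ba10} D.~Barbasch, The unitary spherical spectrum for split classical groups, J. Inst. Math. Jussieu 9 (2010).
\bibitem{BCP} D.~Barbasch, D.~Ciubotaru and A.~Pantano, Unitarizable minimal principal series of reductive groups, arXiv:0804.1937.
\bibitem{BMSZ} D.~Barbasch, J.-J.~Ma, B.~Sun and C.-B.~Zhu, Special unipotent representations of real classical groups: construction and unitarity, arXiv:1712.05552.
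\bibitem{BM89} D.~Barbasch and A.~Moy, A unitarity criterion for $p$-adic groups, Invent. Math. 98 (1989).
\bibitem{BM96} D.~Barbasch and A.~Moy, Unitary spherical spectrum for $p$-adic classical groups, Acta Appl. Math. 44 (1996).
\bibitem{Ci} D.~Ciubotaru, Generic spherical unitary dual for Chevalley groups over local fields, arXiv:2608.05767.
\bibitem{CT} D.~Ciubotaru and P.~Trapa, Functors for unitary representations of classical real groups and affine Hecke algebras, Adv. Math. 227 (2011).
\bibitem{DM} D.~Davis and L.~Mason-Brown, The FPP conjecture for real reductive groups, arXiv:2411.01372.
\bibitem{GI} W.~T.~Gan and A.~Ichino, The Gross--Prasad conjecture and local theta correspondence, Invent. Math. 206 (2016).
\bibitem{Go} D.~Gourevitch, Composition series for degenerate principal series of $GL(n)$, arXiv:1510.05255.
\bibitem{He} H.~He, Unipotent representations and quantum induction, preprint, 2002.
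\bibitem{Ho} R.~Howe, Transcending classical invariant theory, J. Amer. Math. Soc. 2 (1989).
\bibitem{HL} R.~Howe and S.~T.~Lee, Degenerate principal series representations of $GL_n(\C)$ and $GL_n(\R)$, J. Funct. Anal. 166 (1999).
\bibitem{KR} S.~Kudla and S.~Rallis, Degenerate principal series and invariant distributions, Israel J. Math. 69 (1990).
\bibitem{LZ} S.~T.~Lee and C.-B.~Zhu, Degenerate principal series and local theta correspondence II, Israel J. Math. 100 (1997).
\bibitem{Lo} H.~Y.~Loke, Howe quotients of unitary characters and unitary lowest weight modules (with an appendix by S.~T.~Lee), Represent. Theory 10 (2006).
\bibitem{Mi} S.~D.~Miller, Non-unitarity outside the fundamental parallelepiped, arXiv:2608.11355.
\bibitem{PPS10} A.~Pantano, A.~Paul and S.~Salamanca-Riba, Unitary genuine principal series of the metaplectic group, Represent. Theory 14 (2010).
\bibitem{PPS14} A.~Pantano, A.~Paul and S.~Salamanca-Riba, Unitary principal series of split orthogonal groups, Pacific J. Math. 271 (2014).
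\bibitem{SV} B.~Speh and D.~Vogan, Reducibility of generalized principal series representations, Acta Math. 145 (1980).
\bibitem{SZ} B.~Sun and C.-B.~Zhu, Conservation relations for local theta correspondence, J. Amer. Math. Soc. 28 (2015).
\bibitem{V81} D.~Vogan, \emph{Representations of real reductive Lie groups}, Birkh\"auser, 1981.
\bibitem{V86} D.~Vogan, The unitary dual of $GL(n)$ over an archimedean field, Invent. Math. 83 (1986).
\bibitem{V94} D.~Vogan, The unitary dual of $G_2$, Invent. Math. 116 (1994).
\bibitem{Ya} S.~Yamana, Degenerate principal series representations for quaternionic unitary groups, Israel J. Math. 185 (2011).
\end{thebibliography}
\end{document}
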